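\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sn}{\mathrm{S}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Subgroups of symmetric groups: an asymptotic formula and the typical structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the number of subgroups of the symmetric group $\Sn_n$ up to a factor that tends to $1$ exponentially fast. In particular, this number is $2^{n^2/16+(7/8)n\log n+O(n)}$. We also describe all but an exponentially small proportion of the subgroups. It follows that the longest orbit of a random subgroup has length $8$, and that a random subgroup is nilpotent when $n$ is even but not when $n$ is odd. This answers three questions of Roney-Dougal and Tracey.

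\smallskip
\noindent MSC areas: 20B35, 20E07, 05A16, 20P05.
\end{abstract}

\section{Introduction}

In this paper, we give an asymptotic formula for the number $|\Sub(\Sn_n)|$ of subgroups of $\Sn_n$, and identify the groups that account for it. Logarithms are to the base $2$, and implied constants are absolute.

Pyber \cite{Pyber} showed in 1993 that $|\Sub(\Sn_n)|=2^{O(n^2)}$, and conjectured that the exponent is $n^2/16+o(n^2)$. Roney-Dougal and Tracey \cite[Theorem~1]{RT} proved this conjecture in the form
\[2^{n^2/16+\alpha n\log n}\le|\Sub(\Sn_n)|\le 2^{n^2/16+\beta n^{3/2}}\]
for some positive constants $\alpha$ and $\beta$. To our knowledge these are the best bounds to date. The first of three questions raised in \cite{RT} is whether $n^{3/2}$ can be replaced by $n\log n$. Our main result shows that it can, and goes much further. Write $g_h$ for the number of subspaces of $\F_2^h$, and $[x^n]f$ for the coefficient of $x^n$ in $f$.

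\begin{MainTheorem}\label{thm:main}
There are real numbers $\epsilon_n$ with $|\epsilon_n|\le 2^{-n/4+O(\sqrt n)}$ such that
\[|\Sub(\Sn_n)|=(1+\epsilon_n)\,n!\;g_{\lfloor n/2\rfloor}\;[x^n]\left(1+x+\frac{x^3}{6}\right)\exp\left(\frac{x^2}{2}+\frac{x^4}{6}+\frac{x^8}{384}\right).\]
\end{MainTheorem}

The right hand side can be estimated in closed form. Let
\[c_h=\prod_{i\ge1}(1-2^{-i})^{-1}\sum_{j\in\mathbb Z}2^{-(j-h/2)^2}.\]
This depends only on the parity of $h$, and is approximately $7.372$ in both cases.

\begin{MainTheorem}\label{thm:closed}
Let $h=\lfloor n/2\rfloor$. Let $\omega_n=1$ if $n$ is even, and $\omega_n=(48n)^{3/8}/6$ if $n$ is odd. Then
\[|\Sub(\Sn_n)|\sim\frac{c_h\,\omega_n}{\sqrt2\,\e^{4/3}}\;2^{h^2/4}\left(\frac{n^7}{48\e^7}\right)^{n/8}\exp\left(\sqrt{4n/3}+(3n)^{1/4}\right).\]
In particular, $|\Sub(\Sn_n)|=2^{n^2/16+(7/8)n\log n+O(n)}$.
\end{MainTheorem}

Both formulae come from a structure theorem. Let $E\le \Sn_8$ be the subgroup of $C_2\wr\Sn_4$ generated by the even weight elements of the base group and the normal four-subgroup of $\Sn_4$. It is transitive, and extraspecial of order $32$. We call a transitive group \emph{good} if it is permutation isomorphic to one of
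\[C_2\le\Sn_2,\qquad C_2\times C_2\le\Sn_4,\qquad D_8\le \Sn_4,\qquad E\le\Sn_8,\]
and \emph{bad} otherwise. In particular, $\Sn_1$ and $C_4$ are bad. We call $H\le\Sn_n$ \emph{standard} if
\begin{enumerate}[\upshape(i)]
\item the transitive constituents of $H$ are good, except that when $n$ is odd exactly one of them is $\Sn_1$ or $\Sn_3$; and
\item $H$ contains the derived group of the direct product of its transitive constituents.
\end{enumerate}

\begin{MainTheorem}\label{thm:standard}
The proportion of subgroups of $\Sn_n$ that are not standard is $2^{-n/4+O(\sqrt n)}$.
\end{MainTheorem}

This estimate is two-sided, so the constant $1/4$ is sharp.

As in \cite{RT}, a \emph{random subgroup} of $\Sn_n$ is said to have a property if the proportion of subgroups with that property tends to $1$. Kantor conjectured that a random subgroup is nilpotent. This was disproved in \cite[Theorem~4]{RT}, where the proportion of nilpotent subgroups is bounded away from $1$ for $n\equiv3\pmod 4$. The other two questions in \cite{RT} ask whether this proportion might tend to $0$, and whether the orbits of a random subgroup have bounded length. We settle both.

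\begin{MainTheorem}\label{thm:random}
\begin{enumerate}[\upshape(i)]
\item For even $n$, a random subgroup of $\Sn_n$ is a $2$-group. For odd $n$, the proportion of subgroups of $\Sn_n$ that are nilpotent is asymptotic to $(27/n)^{1/4}$.
\item The longest orbit of a random subgroup of $\Sn_n$ has length exactly $8$. The expected numbers of orbits of length $2$ and $4$ are asymptotic to $(3n)^{1/4}$ and $\sqrt{4n/3}$, respectively.
\end{enumerate}
\end{MainTheorem}

Our principal new tool concerns arbitrary finite groups. It says that, when counting epimorphisms onto a small group, little is lost by assuming that they differ only on an abelian normal subgroup. Homomorphisms to $Q$ \emph{agree modulo} $A\unlhd Q$ if they induce the same map to $Q/A$.

\begin{MainTheorem}\label{thm:hom}
Let $H$ and $Q$ be finite groups with $|H|\le2^L$ and $|Q|\le 2^q$, where $L,q\ge1$. Then there exist an abelian normal subgroup $A$ of $Q$, and a set of at least $2^{-8q^3\sqrt L}\,|\Epi(H,Q)|$ epimorphisms from $H$ to $Q$ that all agree modulo $A$.
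\end{MainTheorem}

We use no result of \cite{RT} and no machine computation, so we also obtain a new proof of Pyber's conjecture. Some of the theorems that we quote depend on the classification of finite simple groups. We do borrow three ideas from \cite{RT}. Long orbits are split off because they need few generators, as in \cite[Section~6]{RT}; an earlier reduction of this kind is attributed to Schlage-Puchta in \cite{Tracey}. Epimorphisms are controlled through the centraliser of the image of a normal subgroup, as is done for $p$-groups in \cite[Section~4]{RT}. Finally, the significance of an orbit with constituent $\Sn_3$ was discovered in the proof of \cite[Theorem~4]{RT}. Our list of good groups comes from a theorem of Kov\'acs and Praeger \cite{KP}.

The paper is organised as follows. Section~\ref{sec:back} contains the results that we quote, and some consequences. In Section~\ref{sec:hom} we prove Theorem~\ref{thm:hom}. We use it in Section~\ref{sec:red} to show that groups with many points in bad orbits are rare. In Section~\ref{sec:good} we make a much finer count for products of good groups, and in Section~\ref{sec:proofs} we deduce Theorems~\ref{thm:main}--\ref{thm:random}.

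\section{Background: subdirect products, generation and abelian sections}\label{sec:back}

This section sets up notation and gathers what we need about permutation groups. We write $d(G)$ for the minimal number of generators of $G$, and $d_G(N)$ for the minimal number of normal generators of $N\unlhd G$. We also set
\[r(G)=\dim\Hom(G,\F_2),\qquad w(G)=\max_{N\unlhd G}\dim\Hom_G(N,\F_2),\]
where $\Hom_G$ denotes the $G$-equivariant homomorphisms.

\subsection{Subdirect products and subspaces}

By Goursat's lemma, a subdirect product $X$ of $H\times G$ is determined by the normal subgroup $N=X\cap G$ of $G$ and an epimorphism $H\to G/N$. We shall build permutation groups in this way, one orbit at a time: $H$ will be the restriction to the earlier orbits, and $G$ the next transitive constituent.

A group of order at most $2^q$ has a generating set of size at most $q$, and so has at most $2^{q^2}$ subgroups. We use this without comment.

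\begin{Lemma}\label{lem:restrict}
If epimorphisms $\phi,\psi:H\to Q$ have the same restriction to $M\unlhd H$, then they agree modulo $C_Q(\phi(M))$.
\end{Lemma}
\begin{proof}
For $x\in H$ and $y\in M$ we have $\phi(y)^{\phi(x)}=\phi(y^x)=\psi(y^x)=\phi(y)^{\psi(x)}$.
\end{proof}

The number of $j$-dimensional subspaces of $\F_2^h$ is $2^{j(h-j)}\pi_h/(\pi_j\pi_{h-j})$, where $\pi_j=\prod_{i=1}^j(1-2^{-i})$. This is at most $4\cdot2^{j(h-j)}$, and summing over $j$ gives
\begin{equation}\label{eq:galois}
g_h\sim c_h2^{h^2/4}.
\end{equation}

\subsection{Generating and counting transitive groups}

\begin{Theorem}\label{thm:quoted}
Let $k\ge2$.
\begin{enumerate}[\upshape(i)]
\item {\upshape\cite{LMM}} Each transitive $G\le\Sn_k$ satisfies $d(G)=O(k/\sqrt{\log k})$, and there are $2^{O(k^2/\sqrt{\log k})}$ such groups $G$.
\item {\upshape\cite{Dixon}} Each soluble subgroup of $\Sn_k$ has order at most $24^{k/3}$.
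\item {\upshape\cite{Pyber}} $|\Sub(\Sn_k)|=2^{O(k^2)}$.
\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{lem:pairs}
There are $2^{O(k^2/\sqrt{\log 2k})}$ pairs $(G,N)$ with $G\le\Sn_k$ transitive and $N\unlhd G$. Each of them satisfies $d(G)+d_G(N)=O(k/\sqrt{\log 2k})$.
\end{Lemma}
\begin{proof}
Let $K=\{(x,y)\in G\times G: xN=yN\}$, and extend $K$ by the involution that swaps the coordinates. The result is a transitive subgroup $K^*$ of $\Sn_{2k}$ which determines $(G,N)$, and $d(G)\le d(K)\le2d(K^*)$. If the elements $(x_i,y_i)$ generate $K$, then the $x_iy_i^{-1}$ normally generate $N$, so $d_G(N)\le d(K)$. Now apply Theorem~\ref{thm:quoted}(i) to $K^*$.
\end{proof}

\begin{Lemma}\label{lem:crude}
Let $Q$ be a quotient of $G\le\Sn_k$, and let $|H|\le2^L$ with $L\ge1$. Then $|\Epi(H,Q)|\le24^{k\,d(H)/3}|Q|^{2+\log L}$.
\end{Lemma}
\begin{proof}
Write $\alpha(G)$ for the product of the orders of the abelian composition factors of $G$, and choose $K\le G$ minimal with $\alpha(K)\ge\alpha(G)$. Suppose that $K$ is insoluble. Let $R$ be its soluble radical, let $B/R$ be a minimal normal subgroup of $K/R$, and let $M/R$ be the normaliser in $K/R$ of a nontrivial Sylow subgroup of $B/R$. Then $M<K=MB$, so $\alpha(M)\ge\alpha(K/B)|R|=\alpha(K)$, a contradiction. Thus $K$ is soluble, and $\alpha(Q)\le\alpha(G)\le24^{k/3}$ by Theorem~\ref{thm:quoted}(ii).

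Now let $B$ be a minimal normal subgroup of $Q$, and count the epimorphisms to $Q$ that lift a given one to $Q/B$. If $B$ is abelian then there are at most $|B|^{d(H)}$. Otherwise $B=S^j$ for a nonabelian simple group $S$. Since $B\cap C_Q(B)=1$, Lemma~\ref{lem:restrict} shows that a lift is determined by its restriction to the preimage $M\le H$ of $B$, and $M$ is the same for all lifts. At most $L$ normal subgroups of $M$ have quotient $S$, and $|\mathrm{Aut}(S)|\le|S|^2$ because $S$ is $2$-generated. So there are at most $(L|S|^2)^j\le|B|^{2+\log L}$ lifts. Induction on $|Q|$ gives $|\Epi(H,Q)|\le\alpha(Q)^{d(H)}|Q|^{2+\log L}$.
\end{proof}

\subsection{Good groups and abelian sections of $\Sn_n$}\label{sec:goodgroups}

A good group $P$ of degree $k$ is elementary abelian or extraspecial, and $P/P'\cong\F_2^{k/2}$. It contains its centraliser in $\Sn_k$, and each automorphism of $P$ that is trivial on $P/P'$ is inner. The normaliser of $E$ in $\Sn_8$ is the centraliser $C_2\wr\Sn_4$ of $Z(E)$, of order $384$. Hence the four good groups have $1$, $1$, $3$ and $8!/384$ conjugates in their respective symmetric groups.

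Every transitive extraspecial group of order $32$ and degree $8$ is conjugate to $E$. Indeed, a point stabiliser maps isomorphically onto a totally singular $2$-space for the squaring form. So the group has plus type, and by Witt's theorem all possible point stabilisers are equivalent under automorphisms. Part (i) of the following is therefore the case of $p$-groups in the theorem of Kov\'acs and Praeger.

\begin{Theorem}\label{thm:KP}
\begin{enumerate}[\upshape(i)]
\item {\upshape\cite{KP}} If $P\le\Sn_k$ is a $p$-group then $|P:P'|\le p^{k/p}$. If $p=2$ and equality holds, then $P$ is the direct product of its transitive constituents, each of which is good or is $C_4$.
\item {\upshape\cite{AG}} If $G\le\Sn_k$ is primitive then $|G:G'|\le k$.
\item {\upshape(Tate; see \cite[IV.4.7]{Huppert})} Let $P$ be a Sylow $p$-subgroup of a finite group $N$, and let $K\unlhd N$. If $K\cap P\le\Phi(P)$ then $K$ has a normal $p$-complement.
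\end{enumerate}
\end{Theorem}

For a group $A$ of order $\prod_pp^{v_p}$, let $\sigma(A)=\sum_ppv_p$.

\begin{Lemma}\label{lem:sigma}
Each abelian section $A$ of $\Sn_k$ satisfies $\sigma(A)\le k$.
\end{Lemma}
\begin{proof}
We induct on $k$. Let $G\le\Sn_k$ be minimal subject to having $A$ as a quotient. The kernel lies in $\Phi(G)$, so $G$ is nilpotent. If $G$ is intransitive, then $A$ is an extension of abelian sections of $\Sn_j$ and $\Sn_{k-j}$ for some $0<j<k$, and the result follows because $\sigma$ is additive. If $G$ is transitive, then its Sylow $p$-subgroup acts faithfully on an orbit whose length is the $p$-part $k_p$ of $k$. Theorem~\ref{thm:KP}(i) then gives $\sigma(A)\le\sum_{p\mid k}k_p\le k$.
\end{proof}

\begin{Lemma}\label{lem:gap}
Let $G$ be a transitive group of degree $k$.
\begin{enumerate}[\upshape(i)]
\item $w(G)\le k/2$, with equality only if $G$ is good.
\item If $r(G)=(k-1)/2$ then $G$ is $\Sn_1$ or $\Sn_3$.
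\item There is an absolute constant $\gamma\in(0,1/20]$ such that $w(G)\le(1/2-2\gamma)k$ whenever $G$ is bad.
\end{enumerate}
\end{Lemma}
\begin{proof}
We begin with an observation. Let $P\le\Sn_k$ be a $2$-group with $d(P)\ge\lfloor k/2\rfloor$. By Theorem~\ref{thm:KP}(i), applied on the support of $P$, we have $d(P)=\lfloor k/2\rfloor$, and $P$ is a direct product of good groups with disjoint supports that cover $2\lfloor k/2\rfloor$ points. Suppose that $P$ preserves a partition into parts of the same odd size $b>1$. We claim that each part $\Gamma$ contains a fixed point of $P$.

The stabiliser of $\Gamma$ in $P$ fixes some $x\in\Gamma$; let $\Delta$ be the $P$-orbit of $x$. Since $b$ does not divide $|\Delta|$, the set $\Delta$ is not a union of parts, so $\Gamma\not\subseteq\Delta$. The direct factor of $P$ acting on $\Delta$ therefore fixes a point of $\Gamma$. Hence it stabilises $\Gamma$, and so fixes $x$. Thus $\Delta=\{x\}$, as claimed.

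\smallskip\noindent (i). The inequality follows from Lemma~\ref{lem:sigma}. Suppose that $N\unlhd G$ attains equality, so that $K=N^2[N,G]$ has index $2^{k/2}$ in $N$. The observation applies to a Sylow $2$-subgroup $P$ of $N$, so $P$ has no fixed points and $K\cap P=\Phi(P)$. By Theorem~\ref{thm:KP}(iii), $K$ has a normal $2$-complement $O$. Since $O\unlhd G$, its orbits have a common odd size, so the claim forces $O=1$. Therefore $N=P$ and $K=\Phi(P)$. Now $G$ permutes the good factors of $P$ transitively and centralises $P/\Phi(P)$, so there is only one factor. Thus $P$ is good, and $G$ induces inner automorphisms on it. Hence $G=PC_G(P)=P$.

\smallskip\noindent (ii). Here $k$ is odd, and we may assume that $k\ge3$. The observation applies to a Sylow $2$-subgroup of $G$, which has just one fixed point, so $G$ is primitive. Theorem~\ref{thm:KP}(ii) gives $2^{(k-1)/2}\le k$, so $k\le5$. The transitive groups of degree $5$ have cyclic abelianisation, so $G=\Sn_3$.

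\smallskip\noindent (iii). Since $\dim\Hom_G(N,\F_2)\le d_G(N)$, Lemma~\ref{lem:pairs} shows that $w(G)\le k/4$ for all large $k$. Part (i) deals with the finitely many remaining groups.
\end{proof}

The constant $\gamma$ is fixed from now on.

\section{Counting homomorphisms between finite groups}\label{sec:hom}

In this section we prove Theorem~\ref{thm:hom}, and use it to bound the number of homomorphisms to a section of $\Sn_k$.

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
We may assume that $\Epi(H,Q)\neq\emptyset$. Call a triple $(\Y,D,A)$ \emph{admissible} if $D\unlhd H$, $A\unlhd Q$, and $\Y$ is a nonempty set of epimorphisms $H\to Q$ that are trivial on $D$ and agree modulo $A$. Let $\kappa=7q^2\sqrt L$, and choose an admissible triple that maximises
\[\log|\Y|+L^{-1/2}\log|D|-\kappa\log|A|.\]
Comparison with $(\Epi(H,Q),1,Q)$ shows that $\log|\Y|\ge\log|\Epi(H,Q)|-\sqrt L-\kappa q$, so $\Y$ is large enough. It remains to show that $A$ is abelian, so suppose that $Z:=Z(A)<A$. Maximality has the following consequence.
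\begin{itemize}
\item[($*$)] If $A_1<A$ is normal in $Q$, and the members of $\Y'\subseteq\Y$ agree modulo $A_1$, then $|\Y'|\le2^{-\kappa}|\Y|$.
\end{itemize}

Fix $\phi\in\Y$. Each $\psi\in\Y$ satisfies $\psi(\ker\phi)\le A$. If $\psi(\ker\phi)\le Z$, then $\psi$ induces one of at most $2^{q^2}$ homomorphisms $H/\ker\phi\to Q/Z$. By ($*$), there are at most $2^{q^2-\kappa}|\Y|\le|\Y|/2$ such $\psi$. So for at least half of the pairs $(\phi,\psi)\in\Y^2$ there exists $x\in H$ with $\phi(x)=1$ and $\psi(x)\in A\setminus Z$. For each such pair, these elements $x$ form a union of cosets of $\ker\phi\cap\ker\psi$, which has index at most $2^{2q}$. By averaging, there is a single $x\in H$ for which the sets
\[\Y_0=\{\phi\in\Y:\phi(x)=1\},\qquad \Y_1=\{\psi\in\Y:\psi(x)\in A\setminus Z\}\]
satisfy $|\Y_0||\Y_1|\ge2^{-2q-1}|\Y|^2$. In particular, both have size at least $2^{-3q}|\Y|$.

Let $M$ be the normal closure of $\langle D,x\rangle$ in $H$. The triple $(\Y_0,M,A)$ is admissible, so maximality gives $\log|M:D|\le3q\sqrt L$. The members of $\Y$ therefore have at most $2^{3q^2\sqrt L}$ distinct restrictions to $M$. Hence some subset $\Y'$ of $\Y_1$ has a common restriction $\theta$ to $M$, and
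\[|\Y'|\ge2^{-3q-3q^2\sqrt L}|\Y|>2^{-\kappa}|\Y|.\]
By Lemma~\ref{lem:restrict}, the members of $\Y'$ agree modulo $A_1=C_A(\theta(M))\unlhd Q$. But $A_1<A$, because $\theta(x)\in A\setminus Z$. This contradicts ($*$).
\end{proof}

The next invariant is a weighted form of the generator number. Measuring generation by the cohomology of irreducible modules is an idea that goes back to Gasch\"utz \cite{Gaschutz}.

\begin{Definition}
For a finite group $H$, let
\[\mu(H)=\max_{p,V}\frac{\log|H^1(H,V)|}{p\dim_{\F_p}V},\]
where $p$ runs over the primes and $V$ over the irreducible $\F_p[H]$-modules.
\end{Definition}

Only finitely many terms are nonzero. From $|H^1(H,V)|\le|V|^{d(H)}$ we get $\mu(H)\le d(H)$. Inflation is injective on $H^1$, so $\mu(H/N)\le\mu(H)$ for all $N\unlhd H$.

\begin{Corollary}\label{cor:hom}
With the notation of Theorem~\ref{thm:hom}, suppose that $Q$ is a section of $\Sn_k$. Then $\log|\Hom(H,Q)|\le k\mu(H)+10q^3\sqrt L$.
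\end{Corollary}
\begin{proof}
There are at most $2^{q^2}$ possible images, and we apply Theorem~\ref{thm:hom} to each. If $\phi$ and $\psi$ agree modulo the abelian group $A$, then $x\mapsto\phi(x)^{-1}\psi(x)$ is a cocycle for the action of $H$ on $A$ via $\phi$. So the set provided by the theorem has size at most $|Z^1(H,A)|$. Letting $V$ run over the $H$-composition factors of $A$, we find that
\[|Z^1(H,A)|\le\prod_V|Z^1(H,V)|\le\prod_V|V||H^1(H,V)|\le2^{q+\sigma(A)\mu(H)}.\]
The result now follows from Lemma~\ref{lem:sigma}.
\end{proof}

\section{The reduction to groups with few bad points}\label{sec:red}

A point is \emph{bad} for $H\le\Sn_n$ if the constituent of $H$ on its orbit is bad. The aim of this section is the following stability version of Pyber's conjecture.

\begin{Theorem}\label{thm:stability}
Uniformly for $0\le m\le n$, at most $2^{n^2/16-\gamma^2m^2+o(n^2)}$ subgroups of $\Sn_n$ have exactly $m$ bad points.
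\end{Theorem}

We first study the effect of adding one orbit. Extensions that increase $\mu$ are scarce, and we record this by giving a group $X$ the weight $2^{2\mu(X)^2}$.

\begin{Proposition}\label{prop:step}
Let $G\le\Sn_k$ be transitive, and let $|G|\le2^q$ and $|H|\le2^L$, where $L,q\ge1$. Let $\mathcal X$ be the set of subdirect products of $H\times G$.
\begin{enumerate}[\upshape(i)]
\item Each $X\in\mathcal X$ satisfies $\mu(X)\le\max\{q,\ \mu(H)+k/4\}$. If $G$ is bad, then $k/4$ can be replaced by $(1/4-\gamma)k$.
\item $\displaystyle\sum_{X\in\mathcal X}2^{2\mu(X)^2}\le2^{2\mu(H)^2+k\mu(H)+14q^3\sqrt L}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $X\in\mathcal X$ and $N=X\cap G$. We prove (i) together with the following statement.
\begin{itemize}
\item[($\dagger$)] There is a subgroup $N_0\le N$, normal in $G$, such that $N/N_0$ has at least $2^{2\mu(X)^2-2\mu(H)^2-2q^2}$ complements in $X/N_0$.
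\end{itemize}
This implies (ii). Indeed, each complement is the graph of a homomorphism $H\to G/N_0$, and this homomorphism and $N$ together determine $X$. Hence
\[\sum_{X\in\mathcal X}2^{2\mu(X)^2-2\mu(H)^2-2q^2}\le\sum_{(N,N_0)}|\Hom(H,G/N_0)|.\]
There are at most $2^{2q^2}$ pairs $(N,N_0)$, and Corollary~\ref{cor:hom} applies to each.

Let $V$ be an irreducible $X$-module that attains $\mu(X)$, and write $|V|=p^b$.

\medskip\noindent\textbf{Case I.} Suppose that $N$ acts nontrivially on $V$. Then $N$ has no nonzero fixed vector, so the inflation-restriction sequence embeds $H^1(X,V)$ in $H^1(N,V)$. The latter has order at most $|V|^q$, so $\mu(X)\le q$. This proves (i), and ($\dagger$) holds with $N_0=N$.

\medskip\noindent\textbf{Case II.} Suppose that $N$ acts trivially on $V$. Then $V$ is an $H$-module, and
\[0\to H^1(H,V)\to H^1(X,V)\to\Hom_X(N,V)\]
is an exact sequence of vector spaces over the field $F=\mathrm{End}_X(V)$, where $|F|\le|V|$. Choose cocycles $f_1,\dots,f_a$ whose restrictions to $N$ form an $F$-basis for the image of the last map. Then
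\begin{equation}\label{eq:h1}
pb\,\mu(H)\ge\log|H^1(H,V)|=pb\,\mu(X)-a\log|F|.
\end{equation}

The cocycle $f=(f_1,\dots,f_a):X\to V^a$ restricts to an $X$-homomorphism $N\to V^a$. This is onto, since otherwise its image would be killed by a nonzero $X$-homomorphism $V^a\to V$, giving an $F$-linear relation between the $f_i|_N$. Let $N_0$ be its kernel, which is normal in $X$ and hence in $G$. Then $N/N_0\cong V^a$, and $\{x\in X:f(x)=0\}/N_0$ is a complement to $N/N_0$ in $X/N_0$. There are therefore $|Z^1(H,V)|^a$ complements in all.

Let $\Delta=\mu(X)-\mu(H)\ge0$. From \eqref{eq:h1} and $|F|\le p^b$ we get $a\ge p\Delta/\log p$. Also $a\le a\log|F|\le\log|N:N_0|\le q$. Using \eqref{eq:h1} again, and the fact that $p^2/\log p\ge4$, we obtain
\[a\log|Z^1(H,V)|\ge ap\,\mu(X)-q^2\ge4\Delta\,\mu(X)-q^2\ge2\mu(X)^2-2\mu(H)^2-q^2.\]
This proves ($\dagger$).

If $|V|=2$ then $\Delta\le a/2\le w(G)/2$, and (i) follows from Lemma~\ref{lem:gap}. Otherwise, \eqref{eq:h1} and Lemma~\ref{lem:sigma} give
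\[\Delta\le\frac{\log|N:N_0|}{pb}\le\frac{k\log p}{p^2b}\le\frac{k\log3}{9}<\frac k5\le\left(\frac14-\gamma\right)k,\]
as required.
\end{proof}

The error term in Proposition~\ref{prop:step} is too large when $k$ is close to $n$. We call an orbit of a subgroup of $\Sn_n$ \emph{long} if its length exceeds $\log n$, and treat long orbits separately.

\begin{Lemma}\label{lem:long}
Let $\xi=(\log\log n)^{-1/2}$, and fix disjoint subsets of $\{1,\dots,n\}$, each of size greater than $\log n$. There are $2^{O(\xi n^2)}$ permutation groups $T$ on their union that have these sets as orbits, and each satisfies $d(T)=O(\xi n)$.
\end{Lemma}
\begin{proof}
Add the orbits one at a time. At each step we pass from a group $H$ to a subdirect product $X$ of $H\times G$, where $G$ is transitive of degree $k>\log n$. Let $N=X\cap G$. Some $d(H)+d(G)$ elements of $X$ generate a subgroup that projects onto both $H$ and $G$, and together with normal generators for $N$ in $G$ they generate $X$. By Lemma~\ref{lem:pairs}, $d(X)\le d(H)+O(\xi k)$. So $d(H)=O(\xi n)$ at every stage. By Lemmas~\ref{lem:pairs} and~\ref{lem:crude}, the number of choices for $X$, given $H$, is therefore $2^{O(\xi k^2+\xi kn+k\log^2n)}=2^{O(\xi kn)}$. Now multiply over the orbits.
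\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
We may assume that $n$ is large, so that long orbits are bad. List the orbits of $H\le\Sn_n$ with the long ones first, then the other bad ones, and then the good ones. There are at most $n^n$ possible lists, and $O(n\log n)$ possible values of $M=\lceil\mu(H)\rceil$. So it suffices to bound the size of the set $\mathcal H$ of groups with a given list, and given values of $m$ and $M$.

Let the long orbits contain $s_0$ points. Let the remaining orbits have lengths $k_1,\dots,k_t$, and let $s_j=s_0+k_1+\dots+k_j$. Write $\mathcal H_j$ for the set of restrictions of members of $\mathcal H$ to the first $s_j$ points, and define
\[\Sigma_j=\sum_{K\in\mathcal H_j}2^{2\mu(K)^2},\qquad u(s)=s-4\gamma\min\{s,m\}.\]
By Lemma~\ref{lem:long} there is a number $\theta=o(n)$, depending only on $n$, such that $\theta\ge\log^2n$ and $\mu(K)\le\theta$ for all $K\in\mathcal H_0$. The same lemma gives $\Sigma_0\le2^{o(n^2)}$.

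We apply Proposition~\ref{prop:step} with $q=\log^2n$ and $L=n\log n$. The difference $u(s_j)-u(s_{j-1})$ is $(1-4\gamma)k_j$ for a bad orbit, and $k_j$ for a good one. So Part (i) and induction show that each $K\in\mathcal H_j$ satisfies $\mu(K)\le\theta+u(s_j)/4$. Also $\mu(K)\le M$, since $K$ is a quotient of a member of $\mathcal H$. There are at most $2^{q^2}$ choices for the constituent on the $j$th orbit, so Part (ii) yields
\[\log\Sigma_j\le\log\Sigma_{j-1}+k_j\left(\theta+\min\{M,u(s_{j-1})/4\}\right)+O(\sqrt n\log^7n).\]
The function $u$ is increasing, and $\Sigma_t\ge|\mathcal H|\,2^{2M^2-4M}$. Summing over $j$ therefore gives
\[\log|\mathcal H|\le\int_0^n\min\{M,u(s)/4\}\,ds-2M^2+o(n^2).\]

Since $u'=1-4\gamma$ on $(0,m)$ and $u'=1$ on $(m,n)$, the integral is equal to
\[\int_0^{u(n)}\min\{M,v/4\}\,dv+4\gamma\int_0^m\min\{M,u(s)/4\}\,ds.\]
The first term is $Mu(n)-2M^2$ if $u(n)\ge4M$, and is at most $2M^2$ otherwise. In both cases it is at most $2M^2+u(n)^2/16$. The second term is at most $\gamma(1-4\gamma)m^2/2$. Hence, up to an error $o(n^2)$,
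\[\log|\mathcal H|\le\frac{(n-4\gamma m)^2}{16}+\frac{\gamma(1-4\gamma)m^2}{2}=\frac{n^2}{16}-\frac{\gamma m(n-m)}{2}-\gamma^2m^2.\qedhere\]
\end{proof}

\section{Counting subdirect products of good groups}\label{sec:good}

When there are few bad points, an error of $o(n^2)$ in the exponent is too coarse. In this section we use the explicit structure of the good groups to avoid it.

Throughout, $P=P_1\times\dots\times P_u$ is a direct product of good groups whose degrees sum to $2\ell$. Let $t_4$ of the factors be $D_8$ and $t_8$ of them be $E$, and let $t=t_4+t_8$, so that $t\le\ell/2$. Write $Z_i=P_i'$ and $\ol P_i=P_i/Z_i$. Then $Z:=P'\cong\F_2^t$ is central, and $\ol P:=P/Z\cong\F_2^\ell$. If $P_i$ is nonabelian, then commutation induces a nondegenerate form $\ol P_i\times\ol P_i\to Z_i$.

\begin{Proposition}\label{prop:fine}
Let $B$ be any finite group, let $r=r(B)$, and let $\mathcal S$ be the set of subdirect products of $P_1\times\dots\times P_u\times B$.
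\begin{enumerate}[\upshape(i)]
\item Each member of $\mathcal S$ that contains $Z$ also contains $B'$, and there are at most $g_{\ell+r}$ such members.
\item The number of members of $\mathcal S$ that do not contain $Z$ is at most
\[(\ell+1)\,2^{(\ell+r)^2/4+O((r+1)^2)}\left(2^{t_4-\ell/2}+2^{2t-\ell}\right).\]
\end{enumerate}
In particular, $|\mathcal S|\le(\ell+1)\,2^{(\ell+r)^2/4+O((r+1)^2)}$.
\end{Proposition}
\begin{proof}
(i). Squares in $P$ lie in $Z$. So if $Z\le H\in\mathcal S$, then $H$ contains the subgroup $B^2\ge B'$ generated by the squares in $B$. Now use $(P\times B)/(Z\times B^2)\cong\F_2^{\ell+r}$.

\smallskip\noindent (ii). Fix a subspace $W$ of $Z$ of codimension $c\ge1$. Choose a set $I$ of $c$ indices such that $Z=W\oplus\bigoplus_{i\in I}Z_i$, and for $i\in I$ let $\lambda_i:Z\to Z_i$ be the corresponding projection. Let $s=\sum_{i\in I}\dim\ol P_i$, so that $2c\le s\le\ell$. We first show that
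\begin{equation}\label{eq:W}
|\{H\in\mathcal S:H\cap Z=W\}|\le4(\ell+1)\,2^{(\ell+r+c-s)^2/4+4c(r+4)}.
\end{equation}

For such an $H$, let $Y$ be its image in $\ol P\times B$, and let $U=Y\cap\ol P$. If $x\in U$ and $y\in Y$, then the commutator of their preimages in $H$ lies in $H\cap Z=W$. Applying $\lambda_i$, we see that their coordinates satisfy
\begin{equation}\label{eq:forms}
[x_i,y_i]=\lambda_i\Big(\sum_{j\notin I}[x_j,y_j]\Big)\qquad\text{for all }i\in I.
\end{equation}
The group $Y$ projects onto $\ol P_i$. So $x_i=0$ if and only if the right hand side of \eqref{eq:forms} vanishes for all $y\in Y$.

Let $Y^*$ and $U^*$ be the images of $Y$ and $U$ in $\prod_{j\notin I}\ol P_j\times B$, so that $U^*$ is the kernel of $Y^*\to B$. The kernel of $Y\to Y^*$ lies in $U$, and so is trivial by the previous paragraph. Hence $Y$ is determined by $Y^*$ and the coordinate homomorphisms $\phi_i:Y^*\to\ol P_i$ for $i\in I$. The previous paragraph also shows that $K_i=U^*\cap\ker\phi_i$ is determined by $Y^*$ and $W$. We now count the groups $H$ with $\dim U^*=d$, in three steps.
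\begin{enumerate}[\upshape(a)]
\item The group $Y^*$ is determined by $U^*\le\F_2^{\ell-s}$ and a homomorphism $B\to\F_2^{\ell-s}/U^*$. This gives at most $4\cdot2^{(d+r)(\ell-s-d)}$ choices.
\item Since $|U^*:K_i|\le|\ol P_i|\le2^4$, we have $r(Y^*/K_i)\le r+4$. So there are at most $2^{4(r+4)}$ choices for each of the $c$ maps $\phi_i$.
\item Now $Y$, and hence $HZ$, is known. The group $H/W$ is a complement to the central subgroup $Z/W$ of $HZ/W$, so there are at most $|\Hom(Y,Z/W)|\le2^{c(d+r)}$ choices for $H$.
\end{enumerate}
Since $(d+r)(\ell-s+c-d)\le(\ell+r+c-s)^2/4$, summing over $d$ proves \eqref{eq:W}.

It remains to sum over $W$. For each $c\ge2$ there are at most $4\cdot2^{c(t-c)}$ choices for $W$. From $2c\le s\le\ell$ we get
\[c(t-c)+\frac{(\ell+r+c-s)^2}{4}\le c(t-c)+\frac{(\ell+r-c)^2}{4}\le\frac{(\ell+r)^2}{4}-c\left(\frac\ell2-t\right)-\frac{3c^2}{4}.\]
Here $-c(\ell/2-t)\le2t-\ell$, and $\sum_c2^{-3c^2/4+4c(r+4)}=2^{O((r+1)^2)}$. So these $W$ are accounted for by the term $2^{2t-\ell}$.

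Now let $c=1$. If $W$ fails to contain $Z_i$ for some factor $P_i\cong E$, then we take $I=\{i\}$, so that $s-c=3$. There are at most $2^t$ such $W$, and $t-3\ell/2\le2t-\ell$, so they are accounted for by the same term. At most $2^{t_4}$ hyperplanes $W$ remain. For these $s-c=1$, and they give the term $2^{t_4-\ell/2}$.

The last assertion follows from (i), (ii) and \eqref{eq:galois}, since $t_4\le t\le\ell/2$.
\end{proof}

Next we count the groups $P$. Let $\mathcal P_\ell$ be the set of direct products of good groups whose supports partition a fixed set of size $2\ell$. By Section~\ref{sec:goodgroups} and the exponential formula,
\begin{equation}\label{eq:egf}
\sum_{P\in\mathcal P_\ell}z_4^{t_4}z_8^{t_8}=(2\ell)!\,[y^\ell]\exp\left(\frac y2+\frac{(1+3z_4)y^2}{24}+\frac{z_8y^4}{384}\right).
\end{equation}
In particular $|\mathcal P_\ell|=(2\ell)!\,a_\ell$, where
\[a_\ell=[y^\ell]\exp F(y),\qquad F(y)=y/2+y^2/6+y^4/384.\]

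\begin{Lemma}\label{lem:saddle}
Let $\ell\ge1$ and $\rho=(96\ell)^{1/4}$.
\begin{enumerate}[\upshape(i)]
\item $a_\ell\sim(8\pi\ell)^{-1/2}\rho^{-\ell}\exp(\ell/4+\rho^2/6+\rho/2-4/3)$, and hence $a_{\ell-1}/a_\ell\sim\rho$.
\item $a_{\ell-1}\le2\ell a_\ell$.
\item The mean of $2^{t_4-\ell/2}+2^{2t-\ell}$ over $\mathcal P_\ell$ is at most $2^{-\ell/2+O(\sqrt\ell)}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i). The polynomial $F$ is aperiodic with nonnegative coefficients, so the saddle point formula \cite[Section~VIII.5]{FS} gives
\[a_\ell\sim(2\pi b)^{-1/2}\exp(F(y_0)-\ell\ln y_0).\]
Here $y_0>0$ solves $y_0F'(y_0)=\ell$, so that it minimises $F(y)-\ell\ln y$, and $b=y_0F'(y_0)+y_0^2F''(y_0)$. We have $y_0=\rho(1+O(\rho^{-2}))$ and $b\sim4\ell$. For $y=\rho\e^v$ with $v=O(\rho^{-2})$,
\[F(y)-\ell\ln y=\ell/4-\ell\ln\rho+\rho^2/6+\rho/2+(2\ell v^2+\rho^2v/3)+o(1).\]
The bracket has minimum value $-4/3$, attained at $v=-8\rho^{-2}$.

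\smallskip\noindent (ii). Differentiating $\exp F$ gives $\ell a_\ell=a_{\ell-1}/2+a_{\ell-2}/3+a_{\ell-4}/96$.

\smallskip\noindent (iii). Let $(z_4,z_8)$ be $(2,1)$ or $(4,4)$. Evaluating the series in \eqref{eq:egf} at $y=\rho z_8^{-1/4}$ bounds its $\ell$th coefficient by $z_8^{\ell/4}\rho^{-\ell}\e^{\ell/4+O(\sqrt\ell)}$. By (i), this is $z_8^{\ell/4}a_\ell2^{O(\sqrt\ell)}$. So the means of $2^{t_4}$ and $2^{2t}$ are at most $2^{O(\sqrt\ell)}$ and $2^{\ell/2+O(\sqrt\ell)}$, respectively.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main}--\ref{thm:random}}\label{sec:proofs}

We count the standard subgroups first, and then bound the number of others. Let $h=\lfloor n/2\rfloor$. Let $b_n=a_h$ if $n$ is even, and $b_n=a_h+a_{h-1}/6$ if $n$ is odd, so that $b_n$ is the coefficient in Theorem~\ref{thm:main}.

\begin{Lemma}\label{lem:standard}
There are $n!\,b_n$ possibilities for the direct product $D$ of the transitive constituents of a standard subgroup of $\Sn_n$. Each arises from $(1-O(n2^{-n/4}))g_h$ standard subgroups.
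\end{Lemma}
\begin{proof}
If $n$ is even then there are $|\mathcal P_h|=n!\,b_n$ groups $D$. If $n$ is odd then there are $n|\mathcal P_h|+\binom n3|\mathcal P_{h-1}|=n!\,b_n$. In all cases $D/D'\cong\F_2^h$. The standard subgroups giving rise to $D$ correspond to the subspaces that project onto the abelianisation of every factor. Any other subspace lies in one of $O(n)$ fixed hyperplanes, and $g_{h-1}=O(2^{-n/4}g_h)$ by \eqref{eq:galois}.
\end{proof}

\begin{Proposition}\label{prop:nonstandard}
At most $2^{-n/4+O(\sqrt n)}\,n!\,b_ng_h$ subgroups of $\Sn_n$ are not standard.
\end{Proposition}
\begin{proof}
Let $R=n!\,a_h2^{h^2/4}$. By \eqref{eq:galois}, it suffices to prove the bound with $R$ in place of $n!\,b_ng_h$, and we may assume that $n$ is large.

Let $H\le\Sn_n$ have $m$ bad points, and write $n-m=2\ell$. Let $B$ be the restriction of $H$ to the bad points, and let $P$ be the direct product of the good constituents. Then $H$ lies in the set $\mathcal S$ of Proposition~\ref{prop:fine}. Let $r=r(B)$, and define
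\[f=\lfloor m/2\rfloor-r=h-(\ell+r).\]
If $G_1,\dots,G_j$ are the transitive constituents of $B$, then adding orbits one at a time shows that $r\le\sum_iw(G_i)$. So Lemma~\ref{lem:gap} gives
\begin{equation}\label{eq:r}
r\le(m-j)/2\qquad\text{and}\qquad r\le(1/2-2\gamma)m.
\end{equation}
In particular, $f\ge0$. Let $\delta>0$ be a small absolute constant, to be chosen in Case II.

\medskip\noindent\textbf{Case I: $f=0$.} By \eqref{eq:r}, either $m=0$, or $B$ is transitive with $r=(m-1)/2$. In the latter case $B$ is $\Sn_1$ or $\Sn_3$, by Lemma~\ref{lem:gap}(ii). Thus $r\le1$ and $\ell\in\{h-1,h\}$. If $H$ is not standard then it does not contain $P'$, by Proposition~\ref{prop:fine}(i). By Proposition~\ref{prop:fine}(ii) and Lemma~\ref{lem:saddle}, for each $m$ the number of such $H$ is at most
\[\binom nm(2\ell)!\,a_\ell\,2^{h^2/4-\ell/2+O(\sqrt n)}\le2^{-n/4+O(\sqrt n)}R.\]

\medskip\noindent\textbf{Case II: $f\ge1$ and $m\le\delta n$.} Here $m\ge2$. Also $f\ge2\gamma m-1/2$ by \eqref{eq:r}, so $m\le f/\gamma$. Fix $m$ and $f$. There are $\binom nm(2\ell)!\,a_\ell$ choices for $P$ and the set of bad points, and this is at most $n!\,n^ma_h$ by Lemma~\ref{lem:saddle}(ii). There are then $2^{O(m^2)}$ choices for $B$, by Theorem~\ref{thm:quoted}(iii). By Proposition~\ref{prop:fine}, the number of groups $H$ is therefore at most
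\[n!\,a_h\,2^{(h-f)^2/4+O(m^2+m\log n)}\le2^{-fn/4+O(m^2+m\log n)}R\le2^{-f(n/4-O(m+\log n))}R.\]
If $f=1$ then $m\le1/\gamma$, and this is $2^{-n/4+O(\log n)}R$. The implied constants do not depend on $\delta$. So we may choose $\delta$ such that, for $f\ge2$ and large $n$, the bound is at most $2^{-fn/6}R\le2^{-n/3}R$. There are at most $n^2$ pairs $(m,f)$, so this case contributes at most $2^{-n/4+O(\log n)}R$.

\medskip\noindent\textbf{Case III: $m>\delta n$.} By Theorem~\ref{thm:stability} there are at most $2^{n^2/16-\gamma^2\delta^2n^2+o(n^2)}$ such groups. Since $R\ge2^{(n-1)^2/16}$, this is less than $2^{-n}R$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:standard}]
Theorem~\ref{thm:main}, and the upper bound in Theorem~\ref{thm:standard}, follow at once from Lemma~\ref{lem:standard} and Proposition~\ref{prop:nonstandard}. For the lower bound, a standard subgroup of $\Sn_{n-2}$ has at least two fixed points in $\Sn_n$, so is not standard there. By Lemma~\ref{lem:standard}, Lemma~\ref{lem:saddle}(i) and \eqref{eq:galois}, these groups form a proportion $2^{-n/4+O(\log n)}$ of $\Sub(\Sn_n)$.
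\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $A_n$ be the expression in Lemma~\ref{lem:saddle}(i), evaluated at $\ell=n/2$:
\[A_n=(4\pi n)^{-1/2}(48n)^{-n/8}\exp\left(n/8+\sqrt{4n/3}+(3n)^{1/4}-4/3\right).\]
If $n$ is even then $b_n\sim A_n$. If $n$ is odd then $h-1=n/2-3/2$, so $b_n\sim a_{h-1}/6\sim(48n)^{3/8}A_n/6$. Now combine Theorem~\ref{thm:main} with \eqref{eq:galois} and Stirling's formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Theorem~\ref{thm:standard} and Lemma~\ref{lem:standard}, we change probabilities only by an exponentially small amount if we assume that $H$ is standard, and that the product $D$ of its constituents is uniformly distributed over its $n!\,b_n$ possible values.

\smallskip\noindent (i). A standard group is a $2$-group unless it has a constituent $\Sn_3$, in which case it is not nilpotent. This settles even $n$. For odd $n$, the probability that $D$ has no factor $\Sn_3$ is
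\[\frac{a_h}{a_h+a_{h-1}/6}\sim\frac{6}{(48n)^{1/4}}=\left(\frac{27}{n}\right)^{1/4}.\]

\smallskip\noindent (ii). Condition on the orbit of odd length, if there is one. The rest of $D$ is then uniform in $\mathcal P_\ell$, where $\ell\in\{h-1,h\}$. By the exponential formula and Lemma~\ref{lem:saddle}(i), the expected numbers of orbits of length $2$ and $4$ are
\[\frac{a_{\ell-1}}{2a_\ell}\sim(3n)^{1/4}\qquad\text{and}\qquad\frac{a_{\ell-2}}{6a_\ell}\sim\sqrt{4n/3}.\]
By Markov's inequality, with probability tending to $1$ all but $o(n)$ points lie in orbits of length $8$. No orbit of a standard group is longer.
\end{proof}

\end{document}
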